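\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title{The round disk is the rotation set of a torus homeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the possible shapes of rotation sets of homeomorphisms of the $2$--torus. We show that the round unit disk is the rotation set of an area-preserving homeomorphism, and that so is every convex body bounded by finitely many rational segments and rational conic arcs. These homeomorphisms are obtained by repeatedly splitting fattened tracks in the $3$--torus.
\end{abstract}

\maketitle

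Let $f$ be a homeomorphism of the torus $\T^2=\R^2/\Z^2$ which is isotopic to the identity, and let $\tilde f$ be a lift of $f$ to $\R^2$. The \emph{rotation set} $\rho(\tilde f)$ consists of all limits of sequences
\[
\frac{\tilde f^{\,n_k}(z_k)-z_k}{n_k},\qquad z_k\in\R^2,\quad n_k\to\infty .
\]

Rotation sets were introduced by Micha\l{} Misiurewicz and Krystyna Ziemian \cite{MZ}, who proved that they are compact and convex. Deciding which compact convex sets occur has been a central problem of the subject ever since. For sets with non-empty interior, the list of examples is short. Jaros\l aw Kwapisz realized all polygons with rational vertices \cite{Kw1}, and then a set with infinitely many extreme points \cite{Kw2}. Philip Boyland, Andr\'e de Carvalho and Toby Hall \cite{BCH} found a large family of further examples, in which rational vertices accumulate on one or two irrational ones. In the other direction, the rotation set of a generic homeomorphism is a rational polygon \cite{Pas, GK}, and Patrice Le~Calvez and F\'abio Tal \cite{LT} showed that the boundary of a rotation set never contains a segment of irrational slope with a rational point in its interior.

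To the best of our knowledge, every rotation set found so far has only countably many extreme points. It has been an open question whether there can be uncountably many, the standard test case being a round disk. We answer this question.

\begin{theorem}
\label{thm:Disk}
The unit disk $\{(x,y);\ x^2+y^2\le 1\}$ is the rotation set of an area-preserving homeomorphism of $\T^2$.
\end{theorem}

The proof uses the arithmetic of the circle rather than its symmetry. Say that a compact convex set with non-empty interior is \emph{piecewise conic over $\Q$} if its boundary is made up of finitely many arcs with end points in $\Q^2$, each of which is either a segment or a piece of a non-degenerate conic with rational coefficients.

\begin{theorem}
\label{thm:Conic}
Every convex set which is piecewise conic over $\Q$ is the rotation set of an area-preserving homeomorphism of $\T^2$.
\end{theorem}

This covers all disks with rational center and rational radius. It does not cover the disk $x^2+y^2\le3$, whose boundary has no rational point, and we do not know whether that disk is a rotation set.

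By stopping the construction along suitable arcs of the circle, we can also prescribe the set of extreme points, up to a countable set.

\begin{theorem}
\label{thm:Extreme}
For every closed subset $B$ of the unit circle, there is an area-preserving homeomorphism of $\T^2$ for which the set of extreme points of the rotation set is the union of $B$ and of a countable set.
\end{theorem}

\begin{corollary}
Every number in $[0,1]$ is the Hausdorff dimension of the set of extreme points of some rotation set.
\end{corollary}

All these homeomorphisms are $C^\infty$ outside an invariant compact set of Hausdorff dimension $0$. We make no claim of differentiability on that set.

The construction shares a feature with the work of Xiaodong Zhu and Francis Bonahon on geodesic laminations \cite[Section 3]{ZB}. They observe that, once a fattened train track has been cut open along long enough zippers, the position of a leaf dictates the next edges that it follows, and therefore dictates the leaf itself up to a small error. As a result the space of laminations is totally disconnected, even though their projective measure classes form a continuum. On the punctured torus, one gets a Cantor set lying over a circle of slopes \cite{BZ}. This is the feature needed for Theorem~\ref{thm:Disk}, where a whole circle of asymptotic directions must be carried by orbits that never collide.

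We obtain this feature in the $3$--torus, where $f$ will be the return map of a flow. To each arc of the Farey subdivision of the conic, we associate a fattened track. When the arc is cut in two, its track is split in two different ways, and the third dimension gives enough room to keep both results, side by side. The limit is a Cantor set of laminations. As in \cite{ZB}, the position of a point in a deep track dictates the edges that it follows in the earlier ones, and this is what makes the limit a flow (Proposition~\ref{prop:Unique}). We do not need the polynomial count of zippers of \cite{ZB}, because we are free to make the tracks as thin as we wish.

The main difficulty is to control the orbits that wander from one track to another, since they could enlarge the rotation set. For this, we attach to each track a global coordinate system, in which every orbit is monotone in two of the three coordinates (Lemma~\ref{lem:Monotone}). This confines the rotation set to one side of every rational tangent line of the conic.

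The point of view of flows and of their homology directions is that of Schwartzman \cite{Sch} and Fried \cite{Fri}. Integral changes of coordinates in the $3$--torus were applied to rotation sets by Kwapisz \cite{Kw3}. The only result on rotation sets that our proofs use is that they are compact and convex.

\section{Conic arcs}
\label{sect:Arcs}

Fix a convex set $K$ which is piecewise conic over $\Q$. On a non-degenerate rational conic with one rational point, the rational points are dense. After subdividing the conic arcs of $\partial K$, we can therefore assume that the tangent turns by less than $\pi$ along each of them. We call \emph{marked points} the end points of the conic arcs and segments of $\partial K$. We can also assume that their convex hull $\Pi$ has non-empty interior.

Denote the conic arcs by $J_i$, where $i$ ranges over a set of $m$ indices. Let $T_i$ be the triangle bounded by the chord of $J_i$ and by the tangents at its two end points.

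We write $t$ for the last coordinate of $\R^3$, and we identify the plane containing $K$ with the plane $t=1$. Choose rational linear forms $X_i$, $Y_i$, $Z_i$ on $\R^3$ which are non-negative on $T_i$ and which respectively define the two tangents and the chord. The conic then has equation $Z_i^2=cX_iY_i$ for some rational $c>0$. After rescaling the three forms, we can arrange that $c=1$ and that the invertible linear map
\[
\ell_i=(X_i,Y_i,Z_i)\colon \R^3\to\R^3
\]
has integer coefficients. For the first quadrant of the unit circle, for instance, one can take $\ell_i(x,y,t)=(2t-2y,\ t-x,\ x+y-t)$.

Three convex cones will play a role:
\begin{align*}
O^+&=\{x_1\ge0,\ x_2\ge0,\ x_3\ge0\},\\
O^-&=\{x_1\ge0,\ x_2\ge0,\ x_3\le0\},\\
\Delta&=\{x_3\le x_1\le 3x_3,\ \ x_3\le x_2\le 3x_3\}\subset O^+ .
\end{align*}
Note that $\ell_i^{-1}(O^+)$ is the cone over $T_i$.

\begin{lemma}
\label{lem:Triangles}
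The map $\ell_i$ sends $\Pi$, and every $T_k$ with $k\ne i$, into $O^-$. In addition, the half-plane supporting $K$ along a segment of $\partial K$ contains every $T_k$.
\end{lemma}

\begin{proof}
We have $X_i\ge0$ and $Y_i\ge0$ on $K$, and $Z_i\le0$ at every marked point. This proves the statement for $\Pi$.

Let $g$ be an affine function whose minimum on $T_k$ is not attained at an end point of $J_k$. Then $g$ decreases when one enters $J_k$ from either end, so its minimum on $J_k$ is attained at an interior point. The tangent at that point is a level line of $g$, and it meets $K$ nowhere else. This point is therefore the only minimum of $g$ on $K$.

Now take for $g$ one of $X_i$, $Y_i$, $-Z_i$ with $i\neq k$, or the function defining the half-plane of the statement. Each of these has a minimum on $K$ which is not interior to $J_k$. Its minimum on $T_k$ is consequently attained at a marked point, where it is non-negative.
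\end{proof}

To subdivide the arcs, we use the two elements of $\mathrm{SL}_3(\Z)$ defined by
\begin{align*}
L_0(x_1,x_2,x_3)&=(x_1+x_2-2x_3,\ x_2,\ x_3-x_2),\\
L_1(x_1,x_2,x_3)&=(x_1,\ x_1+x_2-2x_3,\ x_3-x_1).
\end{align*}
Both preserve the quadratic form $x_1x_2-x_3^2$. Their inverses send the standard basis to
\begin{equation}
\label{eq:Bases}
\begin{aligned}
&(1,0,0),\ (1,1,1),\ (2,0,1)&&\text{for }L_0^{-1},\\
&(1,1,1),\ (0,1,0),\ (0,2,1)&&\text{for }L_1^{-1}.
\end{aligned}
\end{equation}

\begin{lemma}
\label{lem:Cones}
For $j=0$, $1$, the cone $L_j^{-1}(O^+)$ is contained in $O^+$. The map $L_j$ sends each of the cones $O^-$, $\Delta$ and $L_{1-j}^{-1}(O^+)$ into $O^-$.
\end{lemma}

\begin{proof}
The first statement follows from \eqref{eq:Bases}. By symmetry, it suffices to prove the second for $j=0$. The inequalities $x_1+x_2\ge 2x_3$, $x_2\ge0$ and $x_3\le x_2$ clearly hold on $O^-$ and on $\Delta$. They also hold at the three vectors of the second line of \eqref{eq:Bases}.
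\end{proof}

An \emph{address} of length $n\ge1$ is a word $w=ij_1\dots j_{n-1}$, where the first letter $i$ is the index of a conic arc and the other letters are $0$ or $1$. An address counts as a prefix of itself. Define $\ell_w=(X_w,Y_w,Z_w)$ inductively by $\ell_{wj}=L_j\ell_w$. In the plane $t=1$, consider the arc
\[
J_w=\{X_wY_w=Z_w^2,\ \ X_w,Y_w,Z_w\ge0\},
\]
and let $a_w\in J_w$ be the point where $X_w=Y_w=Z_w$.

The arc $J_w$ is projectively parametrized by $\ell_w=(a^2,b^2,ab)$ with $a,b\ge0$. In these parameters, $L_0$ and $L_1$ are the two steps $(a,b)\mapsto(a-b,b)$ and $(a,b)\mapsto(a,b-a)$ of the Euclidean algorithm. Thus $a_w$ cuts $J_w$ into $J_{w0}$ and $J_{w1}$, and we recover the classical Farey subdivision. In particular, the largest diameter of an arc $J_w$ with $w$ of length $n$ tends to $0$ as $n$ tends to $\infty$. The lines $X_w=0$ and $Y_w=0$ are the tangents at the end points of $J_w$, and $Z_w=0$ is its chord.

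A \emph{tree} is a set $\cT$ of addresses which contains all the non-empty prefixes of its elements. Let $K_\cT$ be the closed convex hull of the marked points and of the points $a_w$ with $w\in\cT$. When $\cT$ contains every address, $K_\cT=K$.

\begin{lemma}
\label{lem:Inequalities}
A point $z$ of the plane belongs to $K_\cT$ as soon as:
\begin{enumerate}
\item $z$ lies in each half-plane which supports $K$ along a segment of $\partial K$;
\item $X_w(z)\ge0$ and $Y_w(z)\ge0$ for every address $w$;
\item $Z_w(z)\le0$ for every address $w\notin\cT$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (1) and (2), the point $z$ lies in the supporting half-planes of $K$ at a dense set of points of its piecewise smooth boundary. Hence $z\in K$.

Let $K_n$ be obtained from $K$ by replacing $J_w$ with its chord whenever $w\notin\cT$ has length at most $n$ and has all its shorter non-empty prefixes in $\cT$. By (3), $z\in K_n$. An extreme point of $K_n$ is a marked point, or a point $a_w$ with $w\in\cT$, or a point of an arc $J_w$ where $w\in\cT$ has length $n$. Since $a_w\in J_w$, the distance from $z$ to $K_\cT$ is at most the largest diameter of these arcs. It remains to let $n$ tend to $\infty$.
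\end{proof}

From now on we fix a tree $\cT$. Our goal is to realize $K_\cT$ as a rotation set.

\section{The splitting model}
\label{sect:Model}

We work in $\R^3$ with the supremum norm. An object is \emph{periodic} if it is invariant under $\Z^3$. A \emph{line system} is the preimage of a finite union of closed geodesics of $\R^3/\Z^3$, and it is \emph{simple} if it comes from a single closed geodesic. Two line systems become disjoint after a generic translation of one of them.

For $x\in\R^3$, let $\mu(x)\in[0,\frac12]$ be the median of the three distances from $x_1$, $x_2$, $x_3$ to $\Z$. Then $\Gamma=\{\mu=0\}$ is the standard cubical grid, and $\Gamma^*=\{\mu=\frac12\}$ is the dual grid. A \emph{wall} is a plane $x_k=c$ with $c\in\frac12+\Z$, so that $\Gamma^*$ is the set of points lying on at least two walls.

Given two points $o_0$ and $o_1$, set
\[
A_j(x)=L_j(x-o_j)\qquad\text{and}\qquad\Gamma_j=A_j^{-1}(\Gamma).
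\]
The line system $\Gamma_j$ is a grid with vertex set $o_j+\Z^3$, and its directions are listed in \eqref{eq:Bases}.

\begin{lemma}
\label{lem:Position}
One can choose $o_0$ on the wall $x_1=\frac12$ and $o_1$ on the wall $x_2=\frac12$ so that $\Gamma_0$, $\Gamma_1$, $\Gamma^*$ are pairwise disjoint, and so that no line of $\Gamma_0\cup\Gamma_1$ is contained in a wall.
\end{lemma}

\begin{proof}
Let $o=(\frac12,\frac12,\frac12)$. Take $o_0=o+(0,a,b)$ and $o_1=o+(a',0,b')$, where $1$, $a$, $b$, $a'$, $b'$ are linearly independent over $\Q$.

Consider two lines with integer directions $d$ and $d'$, respectively passing through $p+\Z^3$ and $p'+\Z^3$. Let $\nu\ne0$ be an integer vector orthogonal to $d$ and $d'$. The lines can meet only if $\nu\cdot(p-p')\in\Z$. This never holds for $(p,p')=(o_0,o_1)$. For $(p,p')=(o_0,o)$ it forces $\nu$ to be parallel to $(1,0,0)$, which is impossible because every direction of $\Gamma_0$ has a non-zero first coordinate. The case of $(o_1,o)$ is symmetric.

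Finally, a coordinate which is constant on a line of $\Gamma_0\cup\Gamma_1$ takes an irrational value there.
\end{proof}

Fix such points $o_0$, $o_1$. Fix also a simple line system $C$ with direction $(1,1,1)$ which is disjoint from $\Gamma_0\cup\Gamma_1\cup\Gamma^*$.

We need similar data to start the construction. For each conic arc $J_i$, choose an affine map $E_i$ with linear part $\ell_i$. For each marked point $v$, choose a simple line system $C_v$ with direction $(v,1)$. For generic choices, the line systems $E_i^{-1}(\Gamma)$ and $C_v$ are pairwise disjoint.

The set $Q$ of points where $\Gamma_0\cup\Gamma_1$ meets the walls is periodic and discrete, it contains $o_0$ and $o_1$, and each of its points lies on exactly one wall. Choose $R\in(0,1)$ so that each point of $Q$ is at distance more than $2R$ from the other points of $Q$, and from the walls that do not contain it. For $u>0$, set
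\[
V_j=\{\mu\circ A_j\le u\}\qquad\text{and}\qquad V^*=\{\mu\ge\tfrac12-u\}.
\]
By compactness of $\R^3/\Z^3$, we can fix $u<R/12$ so small that:
\begin{enumerate}
\item[(U1)] the sets $V_0$, $V_1$, $V^*$, $C$ are pairwise disjoint, and so are the sets $\{\mu\circ E_i\le u\}$ and $C_v$;
\item[(U2)] a point of $V_0\cup V_1$ at distance at most $u$ from a wall is at distance less than $R/2$ from a point of $Q$ lying on that wall.
\end{enumerate}

The space between the grids will be filled with the help of the next lemma. Its proof is a standard device from foliation theory; compare \cite{Sul}.

\begin{lemma}
\label{lem:Fields}
Let $\Omega\subset\R^3$ be a closed convex cone which has non-empty interior and contains no line. Let $G$, $C_1$, \dots, $C_k$ be pairwise disjoint line systems, where each $C_l$ is simple and has its direction in $\Omega$. Let $D$ be a closed periodic set disjoint from $G$. Then there is a smooth periodic divergence-free vector field, with values in $\Omega$, which vanishes near $G$, is non-zero on $D$, and is non-zero and tangent to $C_l$ along each $C_l$.
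\end{lemma}

\begin{proof}
We work in $\R^3/\Z^3$. Consider an embedded closed curve, together with a tubular neighborhood written as the product of a disk and of a circle. The pull-back of a bump area form on the disk is a closed $2$--form. It therefore corresponds to a divergence-free vector field, which is tangent to the circles and is non-zero along the original curve.

Apply this first to each $C_l$, using a thin tube of parallel geodesics. The resulting fields have values in $\Omega$. Let $N$ be the open set where one of them is non-zero.

Through each point $p\in D-N$ passes a closed geodesic whose direction is interior to $\Omega$. Since we are in dimension $3$, a $C^1$--small perturbation fixing $p$ makes it disjoint from $G$ and from the $C_l$. A thin tube around the new curve provides a field with values in $\Omega$, which is non-zero at $p$ and vanishes near $G$ and the $C_l$. Finitely many such fields suffice for the compact set $D-N$. We add all the chosen fields. No cancellation occurs, because $\Omega$ contains no line.
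\end{proof}

Lemma~\ref{lem:Fields} provides smooth periodic divergence-free fields $\beta_I$, one for each $I\subset\{0,1\}$, one more such field $\xi_\emptyset$, and a number $r\in(0,u/2)$, with the following properties.
\begin{enumerate}
\item[(F1)] The field $\beta_I$ has values in $\Delta$, and is tangent to $C$ along $C$. It is non-zero wherever $\mu\le\frac12-\frac u2$ and $\mu\circ A_j\ge\frac u2$ for all $j\in I$. It vanishes wherever $\mu\ge\frac12-r$, and wherever $\mu\circ A_j\le r$ for some $j\in I$.
\item[(F2)] The field $\xi_\emptyset$ has values in the cone over $\Pi$, and is tangent to $C_v$ along each $C_v$. It is non-zero wherever $\mu\circ E_i\ge\frac u2$ for all $i\in\cT$. It vanishes wherever $\mu\circ E_i\le r$ for some $i\in\cT$.
\end{enumerate}

\section{Fattened tracks}
\label{sect:Tracks}

We now associate two diffeomorphisms $E_w$ and $F_w$ of $\R^3$ to each address $w$, whether or not it belongs to $\cT$. When $w$ has length $1$, the map $E_w$ is already defined.

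Suppose that $E_w$ is known. Pick a number $\delta_w\in(0,r)$, whose size will be specified in Lemma~\ref{lem:Thin}. Choose an odd increasing smooth diffeomorphism $s_w$ of $\R$ which commutes with integer translations and satisfies
\begin{equation}
\label{eq:Stretch}
s_w(\delta_w)=\tfrac12-u,\qquad s_w(\tfrac u2)=\tfrac12-\tfrac u2,\qquad s_w(u)=\tfrac12-r .
\end{equation}
It fixes every point of $\frac12\Z$. Let $\psi_w$ be the map which applies $s_w$ to each of the three coordinates, and set
\[
F_w=\psi_w\circ E_w,\qquad E_{w0}=A_0\circ F_w,\qquad E_{w1}=A_1\circ F_w .
\]

The map $\psi_w$ inflates a very thin neighborhood of $\Gamma$ until it fills most of the space. Its essential property is that, however large the distortion, \emph{its differential is a positive diagonal matrix, and therefore preserves $O^+$ and $O^-$}. Note also that $\mu\circ\psi_w=s_w\circ\mu$, and that
\begin{equation}
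\label{eq:Equivariance}
E_w(p+k)=E_w(p)+\ell_w(k),\quad F_w(p+k)=F_w(p)+\ell_w(k)\qquad\text{for }k\in\Z^3 .
\end{equation}

Consider the periodic function $\mu_w=\mu\circ E_w$. The \emph{track} $\Theta_w$, the \emph{fattened track} $\Phi_w$ and its \emph{core} $\Phi_w'$ are
\[
\Theta_w=\{\mu_w=0\},\qquad \Phi_w=\{\mu_w\le u\},\qquad \Phi_w'=\{\mu_w\le\delta_w\}.
\]

\begin{lemma}
\label{lem:Nested}
The fattened tracks $\Phi_i$ are pairwise disjoint. For every address $w$, the sets $\Phi_{w0}$, $\Phi_{w1}$ and $F_w^{-1}(C)$ are pairwise disjoint and contained in $\Phi_w'$.
\end{lemma}

\begin{proof}
We have $\Phi_{wj}=F_w^{-1}(V_j)$ and $\Phi_w'=F_w^{-1}\{\mu\le\frac12-u\}$, so this follows from (U1).
\end{proof}

A \emph{vertex} of $\Theta_w$ is the preimage under $E_w$ of a point of $\Z^3$. A \emph{half-edge} of $\Theta_w$ is the preimage of a segment of $\Gamma$ of length $\frac12$ issued from a point of $\Z^3$.

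The core $\Phi'_w$ decomposes into switches and edges. A \emph{switch} is the preimage under $E_w$ of a cube $k+[-\delta_w,\delta_w]^3$ with $k\in\Z^3$. An \emph{edge} is the preimage of a box
\[
k+(\delta_w,1-\delta_w)\times[-\delta_w,\delta_w]\times[-\delta_w,\delta_w],
\]
or of a similar box parallel to one of the other two axes. An edge is open in $\Phi_w'$, and its frontier in $\Phi'_w$ consists of two squares, its \emph{ends}, which are contained in switches. In terms of $F_w$, a point of $\Phi_w'$ belongs to an edge exactly when its image is at distance less than $u$ from a wall.

We think of the coordinate $t$ as time. A \emph{cross-section} is the intersection of the closure of an edge with a plane where $t$ is constant. Fix $\tau>0$ such that $t$ varies by more than $\tau$ along every half-edge of every $\Theta_i$. A point in the interior of an edge is \emph{central} if its time differs by more than $\tau$ from the time of every point of the two ends. The central points form an open set.

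\begin{lemma}
\label{lem:Thin}
The numbers $\delta_w$ can be chosen so that, for every address $w$ of length~$n$:
\begin{enumerate}
\item every cross-section of $\Phi_w'$ has diameter at most $2^{-n}$;
\item every vertex of $\Theta_{w0}$ or $\Theta_{w1}$ is a central point of an edge of $\Phi_w'$;
\item if $w=w'j$, the union of a switch of $\Phi_w'$ and of the cross-sections of $\Phi_w'$ that meet it consists of central points of a single edge of $\Phi_{w'}'$;
\item the image of $\Phi_w'\cap\{t=0\}$ in $\T^2$ is covered by finitely many sets whose diameters $d_k$ satisfy $\sum_k d_k^{1/n}\le4^{-n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We proceed by induction on $n$, with the additional hypothesis that $t$ varies by more than $\tau$ along every half-edge of $\Theta_w$. Recall that $E_w$ and $\Theta_w$ do not depend on $\delta_w$, and note that $\Theta_w$ has finitely many vertices and half-edges modulo $\Z^3$.

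Let $i$ be the first letter of $w$. By Lemma~\ref{lem:Cones}, the differential of $E_w^{-1}$ sends $O^+$ into the cone over $T_i$. The three partial derivatives of $t\circ E_w^{-1}$ are therefore positive. By \eqref{eq:Equivariance} they are bounded away from $0$, and $E_w^{-1}$ is Lipschitz. Now, for two points of a cross-section, two of the coordinates of $E_w$ differ by at most $2\delta_w$. Since their times are equal, the remaining coordinate differs by at most a constant times $\delta_w$. Consequently all cross-sections and switches have diameter at most $c\delta_w$, where $c$ is independent of $\delta_w$.

This gives (1) for $\delta_w$ small. It also gives (4), because the number of switches and cross-sections needed to cover $\Phi_w'\cap\{t=0\}$ modulo $\Z^2$ is bounded independently of $\delta_w$. The union considered in (3) lies within $2c\delta_w$ of a vertex of $\Theta_w$, and this vertex is central by property (2) for $w'$. Hence (3) holds for $\delta_w$ small.

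The map $F_w$ sends a vertex of $\Theta_{wj}$ to a point of $o_j+\Z^3$. This point lies on one wall, and is at distance more than $u$ from all the others. The image of the vertex under $E_w$ is therefore at distance less than $\delta_w$ from the midpoint of a unit segment of $\Gamma$. The ends of the corresponding edge are sent within $\delta_w$ of the end points of that segment. By the additional hypothesis, (2) holds for $\delta_w$ small.

It remains to check the additional hypothesis for $wj$. A half-edge of $\Theta_{wj}$ begins at a central point of an edge $e$ of $\Phi_w'$, and it stays in $\Phi_w'$ by Lemma~\ref{lem:Nested}. Its image under $F_w$ begins on a wall where $x_{j+1}$ is constant, and by \eqref{eq:Bases} the coordinate $x_{j+1}$ varies by at least $\frac12>u$ along it. The half-edge must then leave $e$ through one of its ends, which takes a time greater than $\tau$.
\end{proof}

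\section{The vector field $\xi$}
\label{sect:Field}

For $w\in\cT$, let $I(w)=\{j;\ wj\in\cT\}$ and define
\[
\xi_w=\lvert\det DF_w\rvert\,(DF_w)^{-1}\bigl(\beta_{I(w)}\circ F_w\bigr).
\]
This field is smooth and periodic. It is divergence-free because, up to sign, the associated $2$--form is the pull-back of the closed $2$--form associated to $\beta_{I(w)}$.

\begin{lemma}
\label{lem:Monotone}
Let $v\in\cT\cup\{\emptyset\}$, and let $w$ be any address. Then $DF_w(\xi_v)$ has its values in $O^+$ if $w$ is a prefix of $v$, and in $O^-$ otherwise.
\end{lemma}

\begin{proof}
We use the relation $DF_{wj}=D\psi_{wj}\,L_j\,DF_w$, together with Lemma~\ref{lem:Cones} and the fact that $D\psi_{wj}$ and its inverse preserve $O^+$ and $O^-$.

The field $DF_v(\xi_v)$ has values in $\Delta\subset O^+$. Since $L_j^{-1}(O^+)\subset O^+$, the first statement follows by deleting the letters of $v$ one at a time.

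Since $L_j(O^-)\subset O^-$, it suffices to prove the second statement when all the shorter prefixes of $w$ are prefixes of $v$. Suppose first that $w=i$ has length $1$. Then $\xi_v$ has values in the cone over $\Pi$ or, by the first statement, in the cone over some $T_k$ with $k\ne i$. We conclude by Lemma~\ref{lem:Triangles}. Suppose now that $w=w'j$. Either $w'=v$, and $DF_{w'}(\xi_v)$ has values in $\Delta$; or $w'(1-j)$ is a prefix of $v$, and $DF_{w'}(\xi_v)$ has values in $L_{1-j}^{-1}(O^+)$. In both cases, $L_j$ sends these values into $O^-$.
\end{proof}

Choose numbers $\varepsilon_w>0$ so small that the series
\[
\xi=\xi_\emptyset+\sum_{w\in\cT}\varepsilon_w\xi_w
\]
converges in the $C^\infty$ topology. The field $\xi$ is smooth, periodic and divergence-free. Let $K^+$ be the convex hull of $\Pi$ and of the triangles $T_i$. Every term of the series has its values in the cone over $K^+$, so the terms never cancel, and $dt(\xi)>0$ wherever $\xi\neq0$.

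Let $\Lambda$ be the closed periodic set
\[
\Lambda=\bigcap_{n\ge1}\ \bigcup\,\{\Phi_w;\ w\in\cT\text{ has length }n\}.
\]
By Lemma~\ref{lem:Nested}, each point of $\Lambda$ belongs to a unique decreasing sequence of cores $\Phi'_{w_1}\supset\Phi'_{w_2}\supset\cdots$, where $w_n\in\cT$ has length $n$.

\begin{lemma}
\label{lem:Zeros}
The zero set of $\xi$ is $\Lambda$. For every $w\in\cT$, we have $\xi=\varepsilon_w\xi_w\ne0$ on $\Phi_w'-(\Phi_{w0}\cup\Phi_{w1})$. The set $\Lambda_0=\Lambda\cap\{t=0\}$ has Hausdorff dimension $0$.
\end{lemma}

\begin{proof}
By (F1) and \eqref{eq:Stretch}, the field $\xi_w$ vanishes outside $\Phi_w$. It also vanishes on $\Phi_{wj}'$ when $wj\in\cT$, because $\delta_{wj}<r$. Similarly, $\xi_\emptyset$ vanishes on $\Phi_i'$ when $i\in\cT$. In view of Lemma~\ref{lem:Nested}, the only terms that can be non-zero on the core $\Phi_w'$ of some $w\in\cT$ are therefore the $\xi_v$ for which $w$ is a prefix of $v$. It follows that $\xi=0$ on $\Lambda$, and that $\xi=\varepsilon_w\xi_w$ on $\Phi_w'-(\Phi_{w0}\cup\Phi_{w1})$. This last set is disjoint from $\Lambda$.

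Consider $p\notin\Lambda$. If $\mu_w(p)\ge u/2$ for every $w\in\cT$, then $\xi_\emptyset(p)\ne0$ by (F2). Otherwise, there is a longest $w\in\cT$ with $\mu_w(p)<u/2$. Then $\mu(F_w(p))<\frac12-\frac u2$, while $\mu_{wj}(p)\ge u/2$ for $j\in I(w)$. Hence $\xi_w(p)\neq0$ by (F1).

Finally, there are $m2^{n-1}$ addresses of length $n$. Given $\alpha>0$ and $n\ge1/\alpha$, Lemma~\ref{lem:Thin}(4) covers the image of $\Lambda_0$ in $\T^2$ by sets whose diameters satisfy $\sum d_k^\alpha\le m2^{-n}$.
\end{proof}

\section{Orbits and edge paths}
\label{sect:Orbits}

Let $\lambda$ be the largest norm of a point of $K^+$. An \emph{orbit} is a curve $\gamma(t)=(z(t),t)$, defined for all $t\in\R$, such that $z$ is $\lambda$--Lipschitz and such that $\gamma$ is an integral curve of $\xi/dt(\xi)$ whenever it is outside $\Lambda$. This definition imposes no differential equation on $\Lambda$. We will see that the nested tracks nevertheless leave no choice there.

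\begin{lemma}
\label{lem:Edges}
Let $w\in\cT$, and let $\gamma$ be an orbit. Suppose that $\gamma(t_0)$ belongs both to $\Phi_{w0}\cup\Phi_{w1}$ and to an edge $e$ of $\Phi_w'$. Then, in the future as well as in the past, $\gamma$ remains in $e$ until it reaches an end of $e$.
\end{lemma}

\begin{proof}
Set $x(t)=F_w(\gamma(t))$. The point $x(t_0)$ belongs to $V_0\cup V_1$, and is at distance less than $u$ from a wall $W$. By (U2), it is at distance less than $R/2$ from a point $q\in Q\cap W$. Let $H$ be the largest interval containing $t_0$ on which $x(t)$ is at distance less than $u$ from $W$.

We claim that $\lVert x(t)-q\rVert<R$ for all $t\in H$. Otherwise, during some subinterval of $H$, the curve $x$ crosses the shell $R/2\le\lVert x-q\rVert\le R$ from one side to the other. During this crossing it avoids $V^*$ by the choice of $R$, and it avoids $V_0\cup V_1$ by (U2) and the choice of $R$. By Lemma~\ref{lem:Zeros}, its velocity is then a positive multiple of $\beta_{I(w)}$, and so belongs to $\Delta$. One coordinate of $x$ increases by at least $R/2$ during the crossing. By definition of $\Delta$, every coordinate must increase by at least $R/6>2u$. This is impossible for a curve which stays within $u$ of $W$.

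The claim shows that $H$ is bounded, and that $x(t)$ stays at distance more than $u$ from all the walls other than $W$ when $t$ is in the closure of $H$. Therefore $\gamma$ sends $H$ into $e$, and it sends the end points of $H$ into ends of $e$.
\end{proof}

\begin{proposition}
\label{prop:Unique}
If two orbits $\gamma$ and $\gamma'$ pass through the same point of $\Lambda$ at time $t_0$, then they coincide and remain in $\Lambda$ for $\lvert t-t_0\rvert\le\tau$.
\end{proposition}

\begin{proof}
We treat the times $t\ge t_0$, the other case being symmetric. Let $p=\gamma(t_0)$ belong to $\Phi'_{w_1}\supset\Phi'_{w_2}\supset\cdots$, and fix $n\ge2$.

If $p$ is in a switch of $\Phi'_{w_n}$, set $t_1=t_0$. Otherwise $p$ is in an edge $e$ of $\Phi_{w_n}'$. Since $p\in\Phi_{w_{n+1}}$, Lemma~\ref{lem:Edges} shows that both orbits remain in $e$ up to the first time $t_1>t_0$ at which one of them reaches an end of $e$. For each $t\in[t_0,t_1]$, the points $\gamma(t)$ and $\gamma'(t)$ then lie in the same cross-section, and are at distance at most $2^{-n}$ from each other by Lemma~\ref{lem:Thin}(1).

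After time $t_1$, the two orbits might take different exits from the switch. We therefore pass to the previous track. By Lemma~\ref{lem:Thin}(3), the points $\gamma(t_1)$ and $\gamma'(t_1)$ are central in the same edge $e'$ of $\Phi'_{w_{n-1}}$. They also belong to $\Phi_{w_n}$, so Lemma~\ref{lem:Edges} applies to $e'$. By definition of central points, both orbits remain in $e'$ during $[t_1,t_1+\tau]$. Their distance is at most $2^{-n+1}$ during that interval.

Altogether, for $t\in[t_0,t_0+\tau]$, the points $\gamma(t)$ and $\gamma'(t)$ belong to $\Phi_{w_{n-1}}$ and are at distance at most $2^{-n+1}$. Since $\tau$ does not depend on $n$, we can let $n$ tend to $\infty$.
\end{proof}

\begin{proposition}
\label{prop:Homeo}
Exactly one orbit passes through each point of $\R^3$. There is a lift $\tilde f$ of a homeomorphism of $\T^2$, isotopic to the identity, such that the orbit of $(z,0)$ passes through $(\tilde f^{\,n}(z),n)$ for every $n\in\Z$. This map preserves $\Lambda_0$, and restricts to a $C^\infty$ diffeomorphism of its complement.
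\end{proposition}

\begin{proof}
For $\eta>0$, the smooth field $\xi+\eta\,\partial/\partial t$ has a positive last coordinate, and its integral curves are graphs of $\lambda$--Lipschitz functions of $t$. By the Arzel\`a--Ascoli theorem, the integral curves through a given point have a limit along some sequence $\eta\to0$. This limit is an orbit.

Orbits are locally unique at the points of $\Lambda$ by Proposition~\ref{prop:Unique}, and at the other points because $\xi/dt(\xi)$ is smooth there. They are consequently unique. Proposition~\ref{prop:Unique} also shows that an orbit which meets $\Lambda$ is contained in it.

A locally uniform limit of orbits is an orbit. By uniqueness and the Arzel\`a--Ascoli theorem, the orbit through a point therefore depends continuously on that point. Write the orbit of $(z,0)$ as $(\tilde f_t(z),t)$. The maps $\tilde f_t$ form a continuous family of homeomorphisms of $\R^2$, and $\tilde f_0$ is the identity. By periodicity, they commute with $\Z^2$ and $\tilde f_n=\tilde f_1^{\,n}$. We take $\tilde f=\tilde f_1$.
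\end{proof}

\section{The rotation set of $\tilde f$}
\label{sect:Rotation}

The three theorems of the introduction are special cases of the following statement.

\begin{theorem}
\label{thm:Main}
Let $K$ be piecewise conic over $\Q$, and let $\cT$ be a tree. Then $K_\cT$ is the rotation set of an area-preserving homeomorphism of $\T^2$ which is $C^\infty$ outside an invariant compact set of Hausdorff dimension $0$.
\end{theorem}

We first show that the map $\tilde f$ of Proposition~\ref{prop:Homeo} has rotation set $K_\cT$, one inclusion at a time. We will then conjugate it to an area-preserving map.

\begin{lemma}
\label{lem:Lower}
The rotation set $\rho(\tilde f)$ contains $K_\cT$.
\end{lemma}

\begin{proof}
Let $v$ be a marked point. By (U1), the line system $C_v$ is disjoint from all the fattened tracks, so that $\xi=\xi_\emptyset$ on $C_v$. By (F2), the lines of $C_v$ are orbits. Hence $v\in\rho(\tilde f)$.

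Let $w\in\cT$. By (F1) and Lemmas~\ref{lem:Nested} and~\ref{lem:Zeros}, each component of $F_w^{-1}(C)$ is an orbit. By \eqref{eq:Equivariance}, this orbit is invariant under a non-zero integer translation parallel to $\ell_w^{-1}(1,1,1)$, that is, parallel to $(a_w,1)$. It thus corresponds to a periodic point with rotation vector $a_w$.

The lemma follows, since $\rho(\tilde f)$ is closed and convex \cite{MZ}.
\end{proof}

\begin{lemma}
\label{lem:Upper}
The rotation set $\rho(\tilde f)$ is contained in $K_\cT$.
\end{lemma}

\begin{proof}
Let $w$ be an address. By Lemma~\ref{lem:Monotone}, the first two coordinates of $DF_w(\xi)$ are everywhere non-negative. The first two coordinates of $F_w$ are therefore non-decreasing along every orbit disjoint from $\Lambda$. Since $\Lambda_0$ has empty interior in the plane, the same holds along every orbit by continuity. By \eqref{eq:Equivariance}, the difference $F_w-\ell_w$ is bounded. We obtain a constant $c_w$ such that
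\[
X_w\bigl(\tilde f^{\,n}(z)-z,\,n\bigr)\ge-c_w\qquad\text{and}\qquad Y_w\bigl(\tilde f^{\,n}(z)-z,\,n\bigr)\ge-c_w
\]
for all $z\in\R^2$ and $n\ge1$. Dividing by $n$, we see that $X_w\ge0$ and $Y_w\ge0$ on $\rho(\tilde f)$.

If $w\notin\cT$, then $w$ is a prefix of no element of $\cT$, and $DF_w(\xi)$ has its values in $O^-$ by Lemma~\ref{lem:Monotone}. The same argument shows that $Z_w\le0$ on $\rho(\tilde f)$.

Finally, $\xi$ has its values in the cone over $K^+$, and so $\rho(\tilde f)\subset K^+$. By Lemma~\ref{lem:Triangles}, $K^+$ is contained in each half-plane which supports $K$ along a segment of $\partial K$. We have now checked the three conditions of Lemma~\ref{lem:Inequalities}.
\end{proof}

\begin{lemma}
\label{lem:Area}
There is a smooth homeomorphism $g$ of $\R^2$ which commutes with $\Z^2$, is a local diffeomorphism outside $\Lambda_0$, and is such that $g\circ\tilde f\circ g^{-1}$ preserves area.
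\end{lemma}

\begin{proof}
Let $h(x,y)$ be the value of $dt(\xi)$ at $(x,y,0)$. This function is smooth, periodic and non-negative, and it vanishes exactly on $\Lambda_0$. The contraction of the volume form with $\xi$ is a closed $2$--form with $\xi$ in its kernel. It is therefore invariant under the flow of $\xi/dt(\xi)$ on $\R^3-\Lambda$. Restricting it to the planes $t=0$ and $t=1$, we find that $\tilde f$ preserves the measure $h\,dx\,dy$.

Rescale $h$ so that its integral over the unit square is $1$, and set $k(x)=\int_0^1h(x,y)\,dy$. Since $\Lambda_0$ is closed and contains no segment, $k$ is positive. We use the classical triangular rearrangement
\[
g(x,y)=\left(\int_0^xk(s)\,ds,\ \ \frac1{k(x)}\int_0^yh(x,s)\,ds\right).
\]
Its first coordinate is strictly increasing in $x$. Its second coordinate is strictly increasing in $y$, again because $\Lambda_0$ contains no segment. Hence $g$ is a smooth homeomorphism commuting with $\Z^2$. Its Jacobian is $h$, so it sends the measure $h\,dx\,dy$ to the Lebesgue measure.
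\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Since $g$ moves points by a bounded distance, $g\circ\tilde f\circ g^{-1}$ has the same rotation set as $\tilde f$. This set is $K_\cT$ by Lemmas~\ref{lem:Lower} and~\ref{lem:Upper}. The map $g\circ\tilde f\circ g^{-1}$ is smooth outside $g(\Lambda_0)$, which has Hausdorff dimension $0$ because $g$ is Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:Disk}, \ref{thm:Conic} and~\ref{thm:Extreme}]
Theorem~\ref{thm:Conic} is the case of Theorem~\ref{thm:Main} where $\cT$ contains every address. The four quadrants of the unit circle show that the unit disk is piecewise conic over $\Q$, which gives Theorem~\ref{thm:Disk}.

For Theorem~\ref{thm:Extreme}, let $K$ be the unit disk, and let $\cT$ consist of those addresses $w$ for which the closed arc $J_w$ meets $B$. Because the diameters of the arcs $J_w$ tend to $0$, the accumulation points of the set $\{a_w;\ w\in\cT\}$ are exactly the points of $B$. The extreme points of $K_\cT$ are therefore the points of $B$, together with the marked points and the countably many $a_w$ with $w\in\cT$.
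\end{proof}

\end{document}
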